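# The autonomous norm on Ham(T²) is unbounded modulo Hofer's metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional space of homogeneous quasimorphisms on Ham(T²) that vanish on autonomous diffeomorphisms and are Lipschitz for Hofer's metric. Hence, for every $k$, there are Hamiltonian diffeomorphisms arbitrarily Hofer-far from all products of $k$ autonomous ones. The same holds on every compact oriented surface of genus at most one.

## 1. Introduction

Let $\Sigma$ be a compact connected surface with an area form. Write $\|\cdot\|_H$ and $d_H$ for Hofer's norm and metric on $\mathrm{Ham}(\Sigma)$. Let $\mathrm{Aut}$ be the set of autonomous diffeomorphisms and $\overline{\mathrm{Aut}}$ its $C^0$-closure in $\mathrm{Ham}(\Sigma)$. The set $\mathrm{Aut}^k$ of products of $k$ autonomous maps is the ball of radius $k$ for the autonomous norm.

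### Known results

Brandenbursky, Kędra and Shelukhin [BKS] proved that on $T^2$ neither $\mathrm{Aut}^k$ nor $\overline{\mathrm{Aut}}{}^k$ is ever the whole group. For other surfaces see [GG1, BK, B]. Brandenbursky and Marcinkowski [BM] replaced $\mathrm{Aut}$ by the set of zero-entropy maps. With Shelukhin [BMS], they found arbitrarily large $L^p$-balls in the complement of the $k$-fold products. These proofs use Gambaudo–Ghys quasimorphisms, which in general are not Hofer-continuous [Kh2].

For Hofer's metric, the best results I know concern $k=1$. The function $d_H(\cdot,\mathrm{Aut})$ is unbounded:

- in genus at least four (Polterovich–Shelukhin [PS16]), and in genus two and three (Chor);
- on the torus (Khanevsky [Kh1]), where Grunder extended the result to maps of bounded entropy;
- on the sphere (Polterovich–Shelukhin [PS26], which also surveys the work of Chor and Grunder).

These results do not give $k=2$. The standard eggbeater examples themselves lie in $\mathrm{Aut}^2$.

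Hofer-Lipschitz quasimorphisms are known in genus zero [EP, CHMSS], and local substitutes are known in positive genus [MT]. I know of no earlier nonzero example on $\mathrm{Ham}(T^2)$.

### New results

Let $\mathcal Q(\Sigma)$ be the space of homogeneous quasimorphisms on $\mathrm{Ham}(\Sigma)$ that vanish on $\mathrm{Aut}$, are Hofer-Lipschitz, and are $C^0$-continuous.

**Theorem A.** *Let $\Sigma$ have genus $0$ or $1$, with or without boundary. Then $\mathcal Q(\Sigma)$ is infinite-dimensional. More precisely, for every disc $U\subset\Sigma$ there are autonomous $h_1,h_2\in\mathrm{Ham}(U)$ such that the sequences $(\Psi(h_1^ah_2^a))_{a\ge1}$, for $\Psi\in\mathcal Q(\Sigma)$, form an infinite-dimensional space.*

**Corollary B.** *For such $\Sigma$, in particular for $T^2$, the following hold.*

1. *There are $f\in\mathrm{Aut}^2$ and $c_1,c_2>0$ with*
$$d_H\big(f^m,\overline{\mathrm{Aut}}{}^k\big)\ge c_1m-c_2k\qquad\text{for all }m,k\ge1.$$
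*So for every $k$, the autonomous norm exceeds $k$ on Hofer balls of arbitrarily large radius.*
2. *The word norm of the generating set $\overline{\mathrm{Aut}}\cup\{g:\|g\|_H\le1\}$ is unbounded. Every $\mathbb Z^r$ embeds by a homomorphism that is bi-Lipschitz for this norm.*
3. *An inequality as in (1), with constants depending on $f$, holds for all $f$ in a Hofer-open and Hofer-dense subset of $\mathrm{Ham}(\Sigma)$.*

We make no claim about genus at least two, or about the entropy norm.

### Method and credit

We start from an idea of [PS26]. In link Floer theory, each intersection of a strip with the diagonal costs a fixed amount of action and changes a braid by one half twist. Polterovich and Shelukhin use this to compare the values of a braid quasimorphism at the two ends of one continuation strip.

In §3 we instead add the braid quasimorphism to the action filtration. The duality argument of Entov and Polterovich [EP] then produces quasimorphisms on the Hamiltonian group of a sphere.

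In §5 we lift Hamiltonians from $T^2$ to the plane, cut them off in a large square, place the square in a large sphere, and divide by the area. This needs quasimorphisms on $K$-strand braids whose defect is $O(K)$ but which change by only $O(1)$ under a half twist. In §4 we obtain them from the unitary Burau representation [Sq], in the spirit of [GG2].

## 2. Conventions and standard facts

Discs are closed and smoothly embedded in the interior. Area-preserving maps preserve orientation. Hamiltonians on a surface with boundary vanish near the boundary.

We write $\phi_H^t$ for the flow of $H$, $\phi_H=\phi^1_H$, and $\langle H\rangle$ for the mean of $H$ over space and time. The concatenation of two Hamiltonians, after reparametrising time, is $H*G$. The reverse of $H$ is $\bar H_t=-H_{1-t}$. We fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$.

We use the following standard facts; see [Ca, P].

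**(S1)** A quasimorphism of defect at most $D$ is within $D$ of its homogenisation, which has defect at most $4D$. Homogeneous quasimorphisms are conjugation invariant and additive on commuting elements.

**(S2)** If a homogeneous quasimorphism satisfies $|\Psi(f)|\le a\|f\|_H+b$ for all $f$, it is $a$-Lipschitz. To see this, use $\|f^mg^{-m}\|_H\le m\,d_H(f,g)$ and let $m\to\infty$.

**(S3)** Two area-preserving embeddings of a finite disjoint union of discs in a closed connected surface differ by a Hamiltonian diffeomorphism.

**(S4)** $\pi_1\mathrm{Ham}(S^2)=\mathbb Z/2$ and $\pi_1\mathrm{Ham}(T^2)=0$.

**(S5)** For a smooth family $H^s$, the path $s\mapsto\phi_{H^s}$ is generated by the Hamiltonian $G_s$ given by
$$G_s(\phi_{H^s}(x))=\int_0^1(\partial_sH^s_t)(\phi^t_{H^s}(x))\,dt .$$
If $\phi_{H^s}$ does not depend on $s$, this integral is the constant $\frac d{ds}\langle H^s\rangle$.

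In the braid group $B_K$, a *half twist* is a conjugate of $\sigma_1$. For $m\le K$ put
$$z_m=(\sigma_1\cdots\sigma_{m-1})^m,\qquad \rho_m=z_mz_{m-1}^{-1}=\sigma_{m-1}\cdots\sigma_2\sigma_1^2\sigma_2\cdots\sigma_{m-1}.$$
In $\rho_m$, the $m$-th point goes once around the first $m-1$. The $\rho_m$ commute with each other. The spherical braid group $B_K(S^2)$ is the quotient of $B_K$ by the normal closure of $\rho_K$.

## 3. Link spectral invariants twisted by a braid quasimorphism

Let $S$ be a sphere with an area form of any total area. Let $L=L_1\cup\dots\cup L_K$ be a union of $K\ge2$ disjoint circles. For $\lambda,\eta>0$, call $L$ *$(\lambda,\eta)$-monotone* if every component of $S\setminus L$ with $\tau$ boundary circles has area $\lambda-2\eta(\tau-1)$.

Let $X=\mathrm{Sym}^KS\cong\mathbb{CP}^K$, let $\Delta\subset X$ be the diagonal, and let $\mathbf L\subset X\setminus\Delta$ be the image of $L_1\times\dots\times L_K$. Let $A$ be the image of $\pi_1(\mathbf L)$ in $\pi_1(X\setminus\Delta)=B_K(S^2)$.

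A path $x$ in $X\setminus\Delta$ with endpoints on $\mathbf L$ can be closed up inside $\mathbf L$. This gives a braid $\beta_x$ whose double coset $A\beta_xA$ is well defined. An *$L$-chord* of a Hamiltonian $H$ on $S$ is such a path of the form $t\mapsto\{\phi_H^t(x_1),\dots,\phi_H^t(x_K)\}$.

**Theorem 3.1.** *Let $L$ be $(\lambda,\eta)$-monotone. Let $Q$ be a homogeneous quasimorphism on $B_K(S^2)$ of defect at most $D$. Assume that $Q|_A=0$ and that*
$$|Q(\beta\sigma)-Q(\beta)|\le\eta\quad\text{for every braid }\beta\text{ and every half twist }\sigma.$$
*Put $E=12(K\lambda+4D)$. There is a homogeneous quasimorphism $\Xi$ on $\mathrm{Ham}(S)$, of defect at most $E$, with these properties.*

*(a) $|\Xi(f)|\le K\|f\|_H$.*

*(b) Suppose that near each circle $L_i$, with at most $j$ exceptions, $H$ is a function of $t$ alone (which may depend on $i$). Then $|\Xi(\phi_H)|\le2j\max|H|+E$.*

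*(c) Suppose that every $L$-chord $x$ of $H$ can be closed up so that $Q(\beta_x)\in[b_1,b_2]$. Then $\Xi(\phi_H)\in[b_1-E,b_2+E]$.*

### 3.1. The Floer theory we quote

Let $\mathcal N$ be a small open neighbourhood of $\Delta$ whose closure misses $\mathbf L$. As in [CHMSS], choose a symplectic form $\omega_{\mathcal N}$ that tames the complex structure $J_X$ and agrees, outside a compact subset of $\mathcal N$, with the form induced from $S$.

Call a Hamiltonian $F$ on $X$ *admissible* if each $F_t$ is constant on $\mathcal N$. Its chords from $\mathbf L$ to $\mathbf L$ avoid $\mathcal N$. We use only admissible Hamiltonians, and almost complex structures equal to $J_X$ on $\mathcal N$.

The following is proved in [CHMSS, §§4–7]; see also [PS26, §3].

- On $\pi_2(X,\mathbf L)$ one has $\omega_{\mathcal N}(u)+\eta\,u\cdot\Delta=\frac\lambda2\mathrm{Maslov}(u)$.
- Inflating $\omega_{\mathcal N}$ inside $\mathcal N$ makes $\mathbf L$ monotone and does not change the Floer equations for these data. Generic such data compute the monotone Floer theory of $\mathbf L$.
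- For the spin structure used there, the disc potential of $\mathbf L$ is $\sum_Px^{\partial P}$. Here $P$ runs over the components of $S\setminus L$, and $\partial P\in H_1(L)=H_1(\mathbf L)$.

We use complex coefficients and the trivial local system. Monotone Lagrangian Floer theory [Z, LZ] then provides (F1)–(F3).

**(F1) Complexes.** For nondegenerate $F$, the $\mathbb Z$-graded complex $CF_*(F)$ has the capped chords $\hat x$ as a basis. It is finite-dimensional in each degree. The action is
$$\mathcal A(\hat x)=\int_0^1F_t(x(t))\,dt-\omega_{\mathcal N}(\hat x)-\eta\,\hat x\cdot\Delta .$$
Recapping is recorded by an invertible variable $\zeta$, which lowers degree by $2$ and action by $\lambda$. For a small Hamiltonian extending a Morse function on $\mathbf L$, the chords are the critical points, and with constant caps they are graded by Morse index.

Continuation maps identify all the homologies with one algebra $QH_*$. Its product has degree $-K$ and is induced by maps $CF(F)\otimes CF(F')\to CF(F*F')$. Its unit $\mathbf 1$ has degree $K$.

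**(F2) Action estimates.** Each curve $u$ counted by the differential, a continuation map or the product satisfies
$$\mathcal A(\text{output})\le\sum\mathcal A(\text{inputs})-\eta\,u\cdot\Delta+\kappa .$$
Here $\kappa=0$ for the differential, $\kappa=\int_0^1\max(F'_t-F_t)\,dt+\epsilon$ for continuation from $F$ to $F'$, and $\kappa=\epsilon$ for the product. The error $\epsilon$ can be made arbitrarily small. This is the usual energy estimate for $\omega_{\mathcal N}$, together with additivity of intersection numbers.

**(F3) Duality.** Reversing chords and caps identifies $CF_{K-*}(\bar F)$ with the dual complex of $CF_*(F)$. Up to signs it gives the dual basis, and it negates actions.

The classes $\partial P$ sum to zero, so the trivial local system is a critical point of the potential. They span $H_1(\mathbf L)$, because the dual graph of $L$ is a tree. So the Hessian $v\mapsto\sum_P\langle v,\partial P\rangle^2$ is nondegenerate. At a critical point, the Floer algebra of a monotone torus is the Clifford algebra of the Hessian, up to a nonzero factor [BC, §3], [Cho]. This gives:

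**(F4) Algebra.** Over $\mathbb C[\zeta^{\pm1}]$, $QH_*$ is the Clifford algebra on classes $y_1,\dots,y_K$ of degree $K-1$, with $y_iy_j+y_jy_i=2\delta_{ij}\zeta\mathbf 1$.

### 3.2. The twisted filtration

Define
$$q(\beta)=\tfrac12\Big(\sup_{a\in A}Q(a\beta)+\inf_{a\in A}Q(a\beta)\Big).$$
Since $Q|_A=0$, we have $|q-Q|\le D$ and $q(1)=0$. Since $Q$ is homogeneous and conjugation invariant, $q$ is constant on double cosets of $A$ and $q(\beta^{-1})=-q(\beta)$. For half twists $\sigma$ and for $a\in A$,
$$|q(\beta\sigma^{\pm1})-q(\beta)|\le\eta,\qquad|q(\beta a\beta')-q(\beta)-q(\beta')|\le4D. \tag{1}$$
Put $q(x)=q(\beta_x)$ and define the *twisted action*
$$\mathcal A_q(\hat x)=\mathcal A(\hat x)+q(x).$$

**Lemma 3.2.** *Each curve in (F2) satisfies $\mathcal A_q(\text{output})\le\sum\mathcal A_q(\text{inputs})+\kappa$, with an additional $4D$ on the right for the product.*

*Proof.* The compactified domain of $u$ is a disc, and its boundary maps to $X\setminus\Delta$. Near $u^{-1}(\Delta)$ the map is holomorphic. By the identity theorem it meets $\Delta$ in finitely many points, all with positive multiplicity.

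A small generic translation near each such point replaces them by $r=u\cdot\Delta$ positive transverse intersections with the smooth part of $\Delta$. A meridian of that smooth part is a half twist. So the boundary loop of $u$ is a product of $r$ half twists. This observation is from [PS26, §4].

The boundary loop consists of the chords and of paths in $\mathbf L$. By (1),
$$\Big|q(\text{output})-\sum q(\text{inputs})\Big|\le\eta r,$$
with an additional $4D$ for the product. Add this to (F2). ∎

Thus $\mathcal A_q$ filters $CF_*(F)$. The level of a chain is the largest twisted action occurring in it. For homogeneous $0\ne a\in QH_*$, let $c_q(a,F)$ be the least level of a cycle representing $a$. Taking $Q=0$ gives the usual invariant $c_0$.

By Lemma 3.2,
$$\int_0^1\min(F'_t-F_t)\,dt\le c_q(a,F')-c_q(a,F)\le\int_0^1\max(F'_t-F_t)\,dt. \tag{2}$$
So $c_q$ extends by continuity to all admissible $F$. Lemma 3.2 also gives
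$$c_q(ab,F*F')\le c_q(a,F)+c_q(b,F')+4D\qquad(ab\neq0). \tag{3}$$

The number $c_q(a,F)$ is the twisted action of some capped chord of $F$, and
$$\min_xq(x)\le c_q(a,F)-c_0(a,F)\le\max_xq(x), \tag{4}$$
where $x$ runs over the chords of $F$. Both statements are immediate for nondegenerate $F$. They pass to $C^\infty$-limits, because chords subconverge to chords, nearby chords have the same double coset, and the period group $\lambda\mathbb Z$ is discrete.

The twisted spectrum lies in countably many translates of the ordinary spectrum, so it has measure zero. Together with (2), this gives the usual deformation principle:

**(∗)** If along a continuous family $F^s$ the twisted spectrum is $\mathrm{Spec}+b(s)$, with $\mathrm{Spec}$ fixed and $b$ continuous, then $c_q(a,F^s)-b(s)$ is constant.

In particular, reparametrising time does not change $c_q$.

For a small Morse Hamiltonian, the generator $\zeta^mx$ has degree $\mathrm{ind}(x)-2m$ and twisted action close to $-m\lambda$. Hence
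$$\tfrac\lambda2(\deg a-K)\le c_q(a,0)=c_0(a,0)\le\tfrac\lambda2\deg a. \tag{5}$$

**Lemma 3.3.** $c_q(\mathbf 1,F)+c_q(\mathbf 1,\bar F)\le\frac32K\lambda+8D$.

*Proof.* We may assume that $F$ is nondegenerate. Put $c=c_q(\mathbf 1,F)$. The unit is nonzero in the homology of the quotient of $CF_*(F)$ by the chains of level below $c$. So some cocycle of degree $K$, supported on generators of twisted action at least $c$, pairs nontrivially with it.

Reversal negates both $\mathcal A$ and $q$. By (F3), there is therefore $0\ne b\in QH_0$ with $c_q(b,\bar F)\le-c$.

Expand $b$ in the monomials $y_I$, and choose a maximal set $I$ with nonzero coefficient. Taking successive supercommutators with the $y_i$, $i\in I$, turns $b$ into a nonzero multiple of some $\zeta^m\mathbf 1$. Hence
$$\mathbf 1=\sum_ia_i\,b\,a_i'$$
with $a_i,a_i'$ homogeneous. Comparing degrees gives $\deg a_i+\deg a_i'=3K$.

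Apply (3) twice with the zero Hamiltonian, and then (5). This gives $c_q(\mathbf 1,\bar F)\le c_q(b,\bar F)+\frac32K\lambda+8D$. ∎

### 3.3. Proof of Theorem 3.1

Choose neighbourhoods $\mathcal N_i\Subset\mathcal N_i'$ shrinking to $\Delta$. Choose cutoffs $\chi_i:X\to[0,1]$ that vanish on $\mathcal N_i$ and equal $1$ outside $\mathcal N'_i$. For $H$ on $S$, put $\mathrm{Sym}H_t(\{x_1,\dots,x_K\})=\sum_jH_t(x_j)$ and
$$c_q(H)=\lim_{i\to\mathcal U}c_q(\mathbf 1,\chi_i\,\mathrm{Sym}H).$$
The sequence is bounded by (2) and (5). For any compact family of Hamiltonians and all large $i$, the chords of $\chi_i\mathrm{Sym}H$ are exactly the $L$-chords of $H$, and $\chi_i=1$ near them.

Consider a smooth family $H^s$ with a fixed time-one map. Each chord moves with fixed endpoints, so its value of $q$ is constant. By (S5), its action has derivative $K\frac d{ds}\langle H^s\rangle$. By (∗), $c_q(H)-K\langle H\rangle$ depends only on the class of $H$ in the universal cover $\widetilde{\mathrm{Ham}}(S)$.

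Cutting off commutes with concatenation and reversal. So (3) gives
$$c_q(H*G)\le c_q(H)+c_q(G)+4D.$$
With Lemma 3.3 we also get
$$c_q(H)=c_q(H*G*\bar G)\le c_q(H*G)-c_q(G)+\tfrac32K\lambda+12D.$$
Therefore $\Xi_0=c_q-c_0$ is a quasimorphism on $\widetilde{\mathrm{Ham}}(S)$ of defect at most $3K\lambda+12D=E/4$. Let $\Xi$ be its homogenisation. It descends to $\mathrm{Ham}(S)$ by (S4). Put $c_*=c_q(0)=c_0(0)$.

(a) Suppose each $H_t$ has mean zero. By (2), both $c_q(H)-c_*$ and $c_0(H)-c_*$ lie between $K\int\min H_t\,dt$ and $K\int\max H_t\,dt$. Subtract and homogenise.

(b) Put $M=\max|H|$. Choose $G^-\le H\le G^+$, with $G^\pm=\pm M$ near the exceptional circles and $G^\pm=H$ near the others. The chords of $sG^\pm$ are constant. So (∗) gives
$$c_q(G^\pm)=c_0(G^\pm)=c_*+\sum_i\int_0^1G_t^\pm|_{L_i}\,dt.$$
By (2), $c_q(H)$ and $c_0(H)$ lie in one interval of length at most $2jM$. Now use $|\Xi-\Xi_0|\le E/4$.

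(c) Combine (4) with $|q-Q|\le D$ and $|\Xi-\Xi_0|\le E/4$. ∎

## 4. Quasimorphisms on braids with many strands

**Proposition 4.1.** *Let $\ell\ge7$ be prime and put $\theta=\theta_\ell=\frac12-\frac1\ell$. There are homogeneous quasimorphisms $Q_\ell:B_K\to\mathbb R$, compatible with the inclusions $B_K\subset B_{K+1}$, with these properties.*

1. *The defect on $B_K$ is at most $K$. For every half twist $\sigma$, $Q_\ell(\sigma)=0$ and $|Q_\ell(\beta\sigma)-Q_\ell(\beta)|\le\frac12$.*
2. *If $m\theta\in\mathbb Z$, then $Q_\ell(\rho_m)=\theta-m\theta^2$.*
3. *If $K\theta\in\mathbb Z$, then $Q_\ell(\beta\rho)=Q_\ell(\beta)+Q_\ell(\rho_K)$ for all $\beta\in B_K$ and all conjugates $\rho$ of $\rho_K$ in $B_K$.*
4. *$Q_\ell(\sigma_1^a\sigma_2^a)$ equals $0$ if $a\equiv0 \pmod\ell$, and equals $\frac1\ell-\frac16$ if $a\equiv1\pmod \ell$.*

### 4.1. A rotation number

Let $V$ be a nondegenerate Hermitian space. Choose an orthogonal splitting $V=V_-\oplus V_+$ into a negative and a positive definite part. Write $g\in U(V)$ in blocks $\begin{pmatrix}a&b\\c&d\end{pmatrix}$.

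The relations $a^*a-c^*c=1=aa^*-bb^*$ show that $a$ is invertible and that $a^{-1}b$ and $ca^{-1}$ have norm less than $1$. Let $\Phi:\widetilde U(V)\to\mathbb R$ be the continuous lift of $\frac1{2\pi}\arg\det a$ with $\Phi(1)=0$.

The upper left block of $gg'$ is $a(1+Z)a'$, where $Z=a^{-1}b\,c'a'^{-1}$ and $\|Z\|<1$. By continuity,
$$\Phi(gg')-\Phi(g)-\Phi(g')=\frac1{2\pi}\sum_z\mathrm{Arg}(1+z),$$
where $z$ runs over the eigenvalues of $Z$ with multiplicity. Hence
$$|\Phi(gg')-\Phi(g)-\Phi(g')|\le\tfrac14\,\mathrm{rank}(g'-1). \tag{6}$$

Let $r_V$ be the homogenisation of $\Phi$. It has defect at most $\dim V$. It is continuous, being a uniform limit of continuous functions. It does not depend on the splitting, since all splittings are conjugate. It is additive under orthogonal sums. For degenerate $V$, we define $r_V$ using $V/\mathrm{rad}\,V$.

We need three further properties. Elements of $\widetilde U(V)$ are represented by paths $g_t$ starting at the identity.

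**(R1)** *If $g_t$ preserves a splitting that varies continuously with $t$, then $r_V(g)$ is $\frac1{2\pi}$ times the total change of $\arg\det$ on the negative part.*

Indeed, conjugating by a continuous path reduces this to a fixed splitting.

**(R2)** *If $\mathrm{rank}(g'-1)\le1$, then $|r_V(gg')-r_V(g)-r_V(g')|\le\frac12$.*

Let $g''$ be any conjugate of $g'$. Applying (6) to its powers gives $|\Phi(g'')-r_V(g')|\le\frac14$. Write $(gg')^m$ as $g^m$ times $m$ conjugates of $g'$. Apply (6) $m$ times, divide by $m$, and let $m\to\infty$.

**(R3)** *If $V$ is nondegenerate and $(g_t-1)V\subset W$ for all $t$, then $r_V(g)=r_W(g|_W)$.*

Each $g_t$ is the identity on $W^\perp$. Put $I=W\cap W^\perp$, and write $W=I\oplus W_0$ and $W^\perp=I\oplus W_1$. Then $(W_0\oplus W_1)^\perp=I\oplus I'$ with $I'$ isotropic. Conjugate by the isometry that is $\tau>0$ on $I$, $\tau^{-1}$ on $I'$, and $1$ on $W_0\oplus W_1$. As $\tau\to0$, the path converges to the sum of the induced path on $W_0\cong W/I$ and the identity on $W_0^\perp$. Now use continuity and conjugation invariance of $r_V$.

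### 4.2. Proof of Proposition 4.1

Put $\alpha=\pi-2\pi\theta=2\pi/\ell$, so that $\sin(\alpha/2)=\cos\pi\theta$. Give $V_K=\mathbb C^{K-1}$ the Hermitian form $h$ with
$$h(e_i,e_i)=1,\qquad h(e_i,e_{i\pm1})=-\frac1{2\cos\pi\theta},$$
and all other entries zero. For a vector $u$ with $h(u,u)=1$, let
$$R_u(s)v=v+(e^{is}-1)h(v,u)u.$$

Send $\sigma_i$ to the path $R_{e_i}(s)$, $0\le s\le\alpha$. Paths with $|i-j|\ge2$ commute. The identity $(e^{i\alpha}-1)^2=-4e^{i\alpha}\sin^2(\alpha/2)$ shows that $R_{e_i}(\alpha)R_{e_{i+1}}(\alpha)$ sends $e_i$ to a multiple of $e_{i+1}$. So this map conjugates the $i$-th path to the $(i+1)$-st.

We thus have a homomorphism $B_K\to\widetilde U(V_K/\mathrm{rad})$. Let $Q_\ell$ be the pullback of the rotation number. Compatibility in $K$ follows from (R3). Statement 1 follows from the defect bound, (R1) and (R2).

**Full twists.** We claim that $z_m$ acts on $V_m$ as a scalar, and that
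$$Q_\ell(z_m)=\sum_{1\le j<m\theta}(j-m\theta). \tag{7}$$

The braid $\delta=(\sigma_1\sigma_3\cdots)(\sigma_2\sigma_4\cdots)\in B_m$ is conjugate to $\sigma_1\cdots\sigma_{m-1}$, so $\delta^m=z_m$. For $1\le j<m/2$, let $u_j$ and $v_j$ be the normalised odd and even parts of $\sum_k\sin(\pi jk/m)e_k$. Then
$$h(u_j,v_j)=-\kappa_j,\qquad\kappa_j=\frac{\cos(\pi j/m)}{\cos\pi\theta}.$$
The space $V_m$ is the orthogonal sum of the planes $\langle u_j,v_j\rangle$ and, for even $m$, of one positive line on which $\delta$ acts by $e^{i\alpha}$.

On the $j$-th plane, $\delta$ is represented by the path $R_{u_j}(s)R_{v_j}(s)$. This has determinant $e^{2is}$ and trace $2e^{is}(1-2\kappa_j^2\sin^2(s/2))$. Its eigenvalues are therefore $e^{i(s\pm\gamma(s))}$, where
$$\sin(\gamma(s)/2)=\kappa_j\sin(s/2),\qquad\gamma(\alpha)=\pi-2\pi j/m.$$
They are distinct for $0<s\le\alpha$. At $s=\alpha$ they equal $e^{2\pi i(\pm j/m-\theta)}$. So $z_m$ acts as the scalar $e^{-2\pi im\theta}$.

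If $j\ge m\theta$, the plane is positive semidefinite and contributes nothing to $Q_\ell(\delta)$. If $j<m\theta$, it has signature $(1,1)$. The two eigenlines are orthogonal and vary continuously. As $s\to0$, the eigenline of $e^{i(s-\gamma(s))}$ tends to the line through $u_j+v_j$, which is negative. By (R1), the plane contributes $(\alpha-\gamma(\alpha))/2\pi=j/m-\theta$. This proves (7).

**Statement 2.** If $m\theta\in\mathbb Z$, the sums (7) for $m$ and $m-1$ both run over $1\le j\le m\theta-1$. Their difference is $-\theta(m\theta-1)$.

**Statement 3.** If $K\theta\in\mathbb Z$, the radical of $V_K$ is spanned by $\sum_k\sin(\pi k\theta)e_k$, whose last coordinate is nonzero. So $V_{K-1}$ maps onto $V_K/\mathrm{rad}$. Both $z_K$ and $z_{K-1}$ therefore act there as scalars. Hence the image of $\rho_K$ is central in the connected group $\widetilde U(V_K/\mathrm{rad})$, and (S1) gives the statement.

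**Statement 4.** The image of $\sigma_i^\ell$ lies over the identity, so it is central, and its rotation number is zero. Thus $Q_\ell(\sigma_1^a\sigma_2^a)$ depends only on $a$ modulo $\ell$. Since $\frac13<\theta<\frac12$, (7) gives $Q_\ell(\sigma_1\sigma_2)=\frac13-\theta=\frac1\ell-\frac16$. ∎

### 4.3. The combinations we use

For $n\ge3$, let $\mathcal V_n$ be the space of finite combinations $Q=\sum\nu_\ell Q_\ell$ such that
$$\sum\nu_\ell\theta_\ell=\sum\nu_\ell\theta_\ell^2=0,\qquad Q(\rho_2)=\dots=Q(\rho_n)=0. \tag{8}$$

**Lemma 4.2.** *The sequences $(Q(\sigma_1^{2a}\sigma_2^{2a}))_{a\ge1}$, for $Q\in\mathcal V_n$, form an infinite-dimensional space.*

*Proof.* Suppose $\nu_{\ell_0}\ne0$. Choose $a$ with $2a\equiv1$ modulo $\ell_0$ and $2a\equiv0$ modulo the other primes that occur. Statement 4 gives $Q(\sigma_1^{2a}\sigma_2^{2a})\ne0$. So the linear map from $\nu$ to the sequence is injective. Finally, (8) imposes only finitely many linear conditions. ∎

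## 5. Proof of Theorem A for the torus

We may take $T^2=\mathbb R^2/\mathbb Z^2$ with area $1$. Given the disc $U$, choose $n\ge4$ so large that
$$\lambda=\frac2{2n+1}\quad\text{satisfies}\quad4\lambda<\mathrm{area}(U).$$
Note that $n\lambda+\lambda/2=1$.

### 5.1. The model cell

Let $C$ be a round disc of area $1$. Divide it into $n$ concentric rings of area $1/n$, the first being a disc. In the interior of the $i$-th ring choose a disc $O_i$ of area $\lambda$ that meets the positive real axis in one segment. Use base points on this axis to identify the braid group of $C$ with $B_n$.

For a Hamiltonian supported in the interior of $C$, we consider chords with respect to $\partial O_1\cup\dots\cup\partial O_n$. Their braids are well defined. We need three examples.

**(E1)** If $H$ is supported in the interior of $O_1$, all chords have trivial braid.

**(E2)** If $H$ is a function of the radius, each strand stays in its ring. So all braids of chords lie in the abelian group $\langle\rho_2,\dots,\rho_n\rangle$.

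**(E3)** For $i=1,2$, take a thin disc neighbourhood of the union of $O_i$, $O_{i+1}$ and the segment between them. Let $h_i$ be the time-one map of an autonomous flow that turns this disc once, in round area-preserving coordinates, and is cut off in a thin collar.

Then $h_i$ fixes every $O_j$ pointwise and has braid $\sigma_i^2$. All chords of the natural isotopy to $(h_1^ah_2^a)^m$ have braid conjugate to $(\sigma_1^{2a}\sigma_2^{2a})^m$.

Both flows are supported in one disc of area less than $4\lambda$. We embed that disc in $U$ and keep the names $h_1,h_2$.

### 5.2. Large spheres

Fix $0\ne Q=\sum\nu_\ell Q_\ell\in\mathcal V_n$. Choose an integer $p>n$ with $p\theta_\ell\in\mathbb Z$ whenever $\nu_\ell\ne0$. Put $\eta=\lambda/(8p)$. Multiply $Q$ by a positive constant so that $\sum|\nu_\ell|\le\eta$.

For an integer $R\geq 3$, put $N=R^2+2$ and $K=pN$. In $S_R=\mathbb C\cup\{\infty\}$ take the following $K$ circles:

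- the circles $\Gamma_j=\{|z|=jp\}$, for $1\le j<N$;
- for each $i\in\{1,\dots,K\}\setminus\{p,2p,\dots,(N-1)p\}$, the circle with diameter $[i,i+\frac14]$.

Use $1,\dots,K$ as base points. For $1\le j\le N$, let $C_j$ be the round disc with diameter $[(j-1)p+\frac12,\ (j-1)p+n+\frac12]$. It contains $n$ small circles and misses all the other circles.

Every complementary region has $\tau\le p+1$ boundary circles, so $\lambda-2\eta(\tau-1)\ge\frac34\lambda>\frac12\lambda$. We can therefore choose an area form on $S_R$ for which the link is $(\lambda,\eta)$-monotone and each $C_j$ has area $1$. By Moser's theorem, $C_j$ with its $n$ small discs is a copy of the model cell.

We check the hypotheses of Theorem 3.1.

- By Proposition 4.1(2) and (8), $Q(\rho_{jp})=0$ for all $j$.
- By Proposition 4.1(3), $Q$ then descends to $B_K(S^2)$.
- The group $A$ is generated by the commuting braids $\rho_{jp}$, so $Q|_A=0$.
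- By Proposition 4.1(1), the half-twist condition holds and the defect is at most $\eta K$.

We obtain homogeneous quasimorphisms $\Xi_R$ on $\mathrm{Ham}(S_R)$. Their constants $E$ are at most $E_0R^2$, with $E_0$ independent of $R$.

The area of $S_R$ exceeds $N$. Fix an area-preserving embedding of a neighbourhood of $[0,R]^2$ in $S_R$.

**Lemma 5.1.** *Fix $w>0$. Let $G$ be a Hamiltonian on $S_R$ such that each $G_t$ vanishes outside $[0,R]^2$ and is constant on $[w,R-w]^2$. Then, for large $R$,*
$$|\Xi_R(\phi_G)|\le c_wR\max|G|+E_0R^2,$$
*where $c_w$ is independent of $R$ and $G$.*

*Proof.* The functions $G_t$ are locally constant outside the annulus between two nested discs whose areas lie in $[(R-2w)^2-1,\ R^2+1]$. The areas enclosed by $\Gamma_1,\dots,\Gamma_{N-1}$ form an arithmetic progression. Its first term and difference do not depend on $R$, and its last term exceeds $R^2+1$.

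By (S3), after conjugation the annulus lies between $\Gamma_i$ and $\Gamma_{i'}$ with $i'-i=O(R)$. It then meets $O(R)$ circles. Apply Theorem 3.1(b). ∎

### 5.3. The limit

Choose $\chi_R:\mathbb R^2\to[0,1]$ supported in $(0,R)^2$ and equal to $1$ on $[1/R,R-1/R]^2$. For a Hamiltonian $H$ on $T^2$ with lift $\tilde H$, regard $H_R=\chi_R\tilde H$ as a Hamiltonian on $S_R$. Define
$$\psi(H)=\lim_{R\to\mathcal U}R^{-2}\,\Xi_R(\phi_{H_R}).$$
By Theorem 3.1(a), the sequence is bounded. If each $H_t$ has mean zero, the same estimate gives
$$|\psi(H)|\le p\int_0^1(\max H_t-\min H_t)\,dt. \tag{9}$$
Since $(H*G)_R=H_R*G_R$, we have
$$|\psi(H*G)-\psi(H)-\psi(G)|\le E_0. \tag{10}$$

**Lemma 5.2.** *If $\phi_{H^0}=\phi_{H^1}$, then $|\psi(H^0)-\psi(H^1)|\le2E_0$.*

*Proof.* By (S4), join $H^0$ to $H^1$ by a smooth family $H^s$ with constant time-one map. Let $G_s$ be the Hamiltonian given by (S5) for the path $g_s=\phi_{H^s_R}$. It vanishes outside $[0,R]^2$, and it is bounded by $\max|\partial_sH^s|$, independently of $R$.

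The lifted flows have bounded speed. So there is $w$, independent of $R$, such that every trajectory ending in $[w,R-w]^2$ stays in the interior of $\{\chi_R=1\}$. By (S5) on the torus, $G_s$ equals the constant $\frac d{ds}\langle H^s\rangle$ on that smaller square.

Lemma 5.1 gives $|\Xi_R(g_1g_0^{-1})|\le O(R)+E_0R^2$. Hence $|\Xi_R(g_1)-\Xi_R(g_0)|\le O(R)+2E_0R^2$. Divide by $R^2$. ∎

Choose a generating Hamiltonian for each element of $\mathrm{Ham}(T^2)$. By (10) and Lemma 5.2, $\psi$ then defines a quasimorphism of defect at most $3E_0$. Its homogenisation $\Psi'$ satisfies
$$|\Psi'(\phi_H)-\psi(H)|\le5E_0\quad\text{for every }H.$$
By (9) and (S2), $\Psi'$ is $p$-Lipschitz for Hofer's metric.

**Lemma 5.3.** *Let $H$ be supported in the interior of a disc $W\subset\mathrm{int}\,C$, and let $\iota:W\to T^2$ be an area-preserving embedding. Suppose that $Q$ takes the value $b$ on the braid of every chord of $H$ in the model cell. Then $|\Psi'(\phi_{\iota_*H})-b|\le6E_0$.*

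*Proof.* By (S3) and conjugation invariance, we may assume $\iota(W)\subset(0,1)^2$. For large $R$, $(\iota_*H)_R$ is then the sum of $R^2$ disjointly supported copies of $H$. By (S3) on $S_R$, we may move these copies to their model positions in $C_1,\dots,C_{R^2}$.

A chord now consists of one model chord in each of these cells, together with constant strands. Its braid is a product of $R^2$ commuting braids, each conjugate to the braid of a model chord. So its $Q$-value is $R^2b$. Theorem 3.1(c) gives $|\psi(\iota_*H)-b|\le E_0$. ∎

Call a function on a surface *radial* if it is supported in the interior of a disc and depends only on the radius in some area-preserving coordinates on that disc. Apply Lemma 5.3 to $m$-th iterates in (E1)–(E3), divide by $m$, and let $m\to\infty$. We obtain:

**(T1)** $\Psi'$ vanishes on $\mathrm{Ham}(W)$ for every disc $W$ of area less than $\lambda$.

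**(T2)** $\Psi'(\phi_H)=0$ for every radial $H$. This uses (8).

**(T3)** $\Psi'(h_1^ah_2^a)=Q(\sigma_1^{2a}\sigma_2^{2a})$.

### 5.4. Vanishing on all autonomous maps

Average over the translations $\tau$ of the torus:
$$\Psi(f)=\int_{T^2}\Psi'(\tau f\tau^{-1})\,d\tau .$$
The integrand is continuous because $\Psi'$ is Hofer-Lipschitz. So $\Psi$ is a Hofer-Lipschitz homogeneous quasimorphism, invariant under conjugation by translations. By (S3), $\Psi=\Psi'$ on $\mathrm{Ham}(W)$ for every disc $W$. Thus (T1)–(T3) hold for $\Psi$.

**Lemma 5.4.** *$\Psi$ vanishes on $\mathrm{Aut}$.*

*Proof.* For $H\in C^\infty(T^2)$, put $\mu(H)=\Psi(\phi_H)$. This functional is continuous in the uniform norm, vanishes on constants, and is additive on Poisson-commuting functions.

By continuity it suffices to treat $H=u\circ H'$, where $H'$ is Morse and $u$ is locally constant near the critical values of $H'$. Then $dH$ is supported in finitely many disjoint annuli, each foliated by level circles of $H'$.

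For each annulus whose circles are contractible, let $H_i$ be the function supported in a disc with $dH_i=dH$ on that annulus and $dH_i=0$ elsewhere. Action-angle coordinates on the annulus extend over the inner disc, so $H_i$ is radial. By (T2), $\mu(H_i)=0$.

The $H_i$ and $H_0=H-\sum H_i$ have disjointly supported differentials, so they Poisson-commute. Hence $\mu(H)=\mu(H_0)$.

The remaining annuli, if any, are essential and therefore parallel. Extend their foliations to a fibration of $T^2$ by circles. Then $H_0$ is constant on the fibres. Action-angle coordinates give an area-preserving diffeomorphism taking this fibration to a linear one. Every area-preserving diffeomorphism of $T^2$ is a Hamiltonian one followed by an affine map. So, after a Hamiltonian conjugation, $H_0$ is constant along a family of parallel closed geodesics.

All translates of $H_0$ now Poisson-commute and have the same value of $\mu$. Suitable finite averages of them converge uniformly to a constant. Hence $\mu(H_0)=0$. ∎

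Entov, Polterovich and Py [EPP] proved that a homogeneous quasimorphism on the Hamiltonian group of a compact surface is $C^0$-continuous if it vanishes on $\mathrm{Ham}(W)$ for all discs $W$ of area below some fixed positive number. By (T1), $\Psi$ is $C^0$-continuous. So $\Psi\in\mathcal Q(T^2)$.

The maps $h_1,h_2$ do not depend on $Q$. By (T3), each sequence in Lemma 4.2 is realised, up to a positive factor, by an element of $\mathcal Q(T^2)$. This proves Theorem A for the torus. ∎

## 6. The other surfaces, and Corollary B

### Surfaces with boundary

After rescaling the area, a surface of genus at most one with nonempty boundary embeds area-preservingly in $T^2$. Extension by the identity preserves autonomous maps, is $C^0$-continuous, and does not increase Hofer's norm. So it suffices to restrict the quasimorphisms of §5.

### The sphere

Normalise the area to $1$ and choose $n$ and $\lambda$ as in §5. Identify the complement of a point with the interior of the model cell. The link $\bigcup\partial O_i$ is $(\lambda,\eta)$-monotone for $\eta=\lambda/(4n-4)$, and $A$ is trivial.

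Let $Q\in\mathcal V_3$. Since $Q(z_3)=0$, its restriction to $B_3$ descends to $B_3/\langle z_3\rangle$. Pull it back by the homomorphism
$$B_4(S^2)\to B_3/\langle z_3\rangle,\qquad\sigma_1,\sigma_3\mapsto\sigma_1,\quad\sigma_2\mapsto\sigma_2 .$$
This is well defined because $\rho_4\mapsto z_3$. Call the pullback $Q'$.

For $\beta\in B_n(S^2)$ and a set $I$ of four base points, let $\beta_I\in B_4(S^2)$ be the sub-braid starting at $I$, closed up using one fixed path for each four-element set. Since $\beta$ permutes these sets, $\sum_IQ'(\beta_I)$ is a quasimorphism. Let $\hat Q$ be its homogenisation. On pure braids it equals the sum itself.

Each four-strand sub-braid of $\rho_m$ is trivial or conjugate to $\rho_2$ or $\rho_3$. So $\hat Q(\rho_m)=0$ for all $m$. In particular $\hat Q$ vanishes on half twists. For a pure braid $\beta$ on the first three strands, only the sets $I\supset\{1,2,3\}$ contribute, so $\hat Q(\beta)=(n-3)Q(\beta)$.

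Rescale $\hat Q$ so that its defect is at most $\eta$. Then Theorem 3.1 applies and gives a Hofer-Lipschitz quasimorphism $\Xi$. Part (c), applied to iterates in (E1)–(E3), shows that $\Xi$ satisfies (T1) and (T2), and satisfies (T3) up to a positive factor.

Every circle on the sphere is contractible, so the first part of the proof of Lemma 5.4 shows that $\Xi$ vanishes on $\mathrm{Aut}$. By [EPP], $\Xi\in\mathcal Q(S^2)$. Lemma 4.2 completes the proof of Theorem A. ∎

### Proof of Corollary B

Let $\Psi\in\mathcal Q(\Sigma)$ have defect $D$ and Lipschitz constant $\Lambda$. It vanishes on $\overline{\mathrm{Aut}}$, so $|\Psi|\le kD$ on $\overline{\mathrm{Aut}}{}^k$. Therefore
$$|\Psi(g)|\le kD+\Lambda\,d_H\big(g,\overline{\mathrm{Aut}}{}^k\big). \tag{11}$$

**(1)** Choose $\Psi$ and $f=h_1^ah_2^a$ with $\Psi(f)\ne0$. Apply (11) to $g=f^m$.

**(2)** Each $\Psi\in\mathcal Q(\Sigma)$ is bounded on the generating set, so $|\Psi|$ is at most a constant times the word norm. Choose $r$ disjoint Hamiltonian images of a small disc $U$. By Theorem A, there are $\Psi_1,\dots,\Psi_r\in\mathcal Q(\Sigma)$ and $f_1,\dots,f_r\in\mathrm{Ham}(U)$ with $\Psi_i(f_j)=\delta_{ij}$.

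Conjugate the $f_j$ into the disjoint discs. They then commute, and $\Psi_i(f_1^{m_1}\cdots f_r^{m_r})=m_i$. This gives the lower Lipschitz bound. The triangle inequality gives the upper bound.

**(3)** The set $\mathcal O=\{f:\Psi(f)\ne0\text{ for some }\Psi\in\mathcal Q(\Sigma)\}$ is Hofer-open. By (11), its elements satisfy the required inequality. It remains to prove density.

Every $f$ is a Hofer limit of maps $f'$ that are the identity on some disc. This is automatic if $\partial\Sigma\ne\emptyset$. Otherwise $f$ has a fixed point, by the Lefschetz or Conley–Zehnder theorem. Its germ there is generated by a Hamiltonian of size $O(|z|^2)$. Cutting this Hamiltonian off at a small radius gives the required Hofer-small correction.

Let $U$ be a very small disc on which $f'$ is the identity. By Theorem A, some $\Psi\in\mathcal Q(\Sigma)$ is not a homomorphism on $\mathrm{Ham}(U)$: it vanishes on $h_1^a$ and $h_2^a$ but not on their product. The defect of a homogeneous quasimorphism is its supremum on commutators (Bavard's lemma, see [Ca]). So $\Psi(g)\ne0$ for some commutator $g$ in $\mathrm{Ham}(U)$.

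The norm $\|g\|_H$ is at most four times the displacement energy of $U$ [P, §2.4], so it is as small as we wish. Since $f'$ and $g$ commute, $\Psi(f'g)=\Psi(f')+\Psi(g)$. Hence $f'$ or $f'g$ lies in $\mathcal O$. ∎
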